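\documentclass[11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\mean}{\mathfrak{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LC}[1]{(\mathrm{LC}_{#1})}
\newcommand{\EI}[1]{(\mathrm{EI}_{#1})}
\newcommand{\HE}[2]{(\mathrm{H}^{#1}_{#2})}
\newcommand{\rest}{\mathbin{\llcorner}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inte}{int}

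\begin{document}

\begin{frontmatter}

\title{Isoperimetric inequalities and Lipschitz connectivity in higher dimensions:\\ a sharp answer based on contractive subdivision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipschitz $k$-connected spaces of finite Nagata dimension satisfy Euclidean isoperimetric inequalities up to dimension $k$. In this paper we determine, for every $k\ge2$, how much of the converse is true. We prove that if a proper geodesic space has a quadratic Dehn function and Euclidean isoperimetric inequalities up to dimension $k$, then $\alpha$-H\"older maps into it extend from subsets of $\R^{k+1}$, for every $\alpha<1$. In particular, all its asymptotic cones are $k$-connected. The extensions come from a contractive, displacement-safe subdivision scheme, and no bound on the dimension of the space is needed. We then show that $\alpha=1$ cannot be reached: there is a doubling polyhedron which satisfies all these inequalities and is Lipschitz $(k-1)$-connected, but is not Lipschitz $k$-connected.
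\end{abstract}

\begin{keyword}
Isoperimetric inequality \sep Lipschitz connectivity \sep H\"older extension \sep asymptotic cone \sep contractivity \sep displacement-safe scheme
\MSC[2020] 53C23 \sep 49Q15 \sep 20F65 \sep 54C20
\end{keyword}

\end{frontmatter}

\section{Introduction}

There are two common ways to express that spheres in a metric space can be filled as efficiently as in a Euclidean space. One is to bound volume: every cycle of dimension $m\le k$ and mass $v$ bounds a chain of mass at most $Cv^{(m+1)/m}$. The other is to bound stretching: every $L$-Lipschitz sphere of dimension at most $k$ bounds a $CL$-Lipschitz ball. The first property, denoted by $\EI{k}$, is central in geometric measure theory and in geometric group theory. The second, termed Lipschitz $k$-connectivity and denoted by $\LC{k}$, governs the extension of Lipschitz maps \cite{Almgren,LS}.

Control of stretching yields control of volume. Basso, Wenger and Young \cite{BWY} proved that $\LC{k}$ implies $\EI{k}$ in complete spaces of finite Nagata dimension. They also proved that, for quasiconvex spaces of this kind, $\EI{k}$ is equivalent to the coning inequalities of \cite{Gromov,Wenger}. The remaining implication, from volume to stretching, is our subject.

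For curves this implication has received much attention. Papasoglu \cite{Papasoglu} showed that groups with a quadratic Dehn function have simply connected asymptotic cones. Lytchak, Wenger and Young \cite{LWY} showed that a quadratic isoperimetric inequality gives $\alpha$-H\"older extensions from subsets of the plane, for all $\alpha<1$. They also raised the question whether it gives Lipschitz $1$-connectivity, see also \cite{Cohen}. In higher dimensions, Riley \cite{Riley} deduced polynomial filling bounds from the connectivity of asymptotic cones. To our knowledge, it was not known for $k\ge2$ whether Euclidean filling bounds imply Lipschitz $k$-connectivity, or even the $k$-connectivity of asymptotic cones.

We settle both questions for every $k\ge2$. Since $\EI{k}$ is a homological condition, we assume in addition, as in the Hurewicz theorem, that loops bound discs of quadratic area. Then $\alpha$-H\"older maps extend from subsets of $\R^{k+1}$ for every $\alpha<1$, and all asymptotic cones are $k$-connected (Theorem~\ref{thm:holder} and Corollary~\ref{cor:cones}). On the other hand, $\LC{k}$ may fail, even in a doubling polyhedron which has both $\EI{k}$ and $\LC{k-1}$ (Theorem~\ref{thm:example}). Thus the range $\alpha<1$ is sharp. The case $k=1$ is not treated here.

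Our terminology comes from the work of Dyn and Sharon \cite{DS} on manifold-valued subdivision. They build weighted means of many points inductively, and prove that a scheme converges from all data once it is contractive and displacement-safe. This criterion involves no comparison with a linear scheme, so it suits spaces with no local structure. We prove an analogous criterion for data on boundaries of cubes. Means of $k+1$ points, together with an isoperimetric filling, provide a refinement rule, and the limits of this rule provide means of $k+2$ points. The device of refining a cube by packing equal holes into it is taken from the planar argument of \cite{LWY}.

The counterexample is also produced by a subdivision rule. Its mechanism is that a current can fill a sphere $c$ by filling $3c$ and $2c$ separately. A Lipschitz map cannot profit from this, since its local degree over almost every point is $\pm1$.

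Section~\ref{sec:background} collects the results that we quote and introduces H\"older means. Section~\ref{sec:convergence} links contractivity to the H\"older exponent of the limit. In Section~\ref{sec:rule} we construct the refinement rule and prove the positive results, and Section~\ref{sec:examples} is devoted to the counterexample. A counting estimate is proved in the appendix.

\section{Background and notation}\label{sec:background}

Throughout, $(X,d)$ is a complete metric space and $B(x,r)$ is a closed ball. We write $n=k+1$ and $Q=[0,1]^n$. The letter $C$ denotes constants which may change from line to line. They depend only on dimensions, exponents and the constants in the hypotheses.

\subsection{Extension properties}

For $0<\alpha\le1$ let $[f]_\alpha=\sup_{x\ne y}d(f(x),f(y))/|x-y|^\alpha$. We say that $X$ has $\HE{\alpha}{m}$ if every $\alpha$-H\"older map $f$ from a subset of $\R^m$ to $X$ has an extension $F\colon\R^m\to X$ with $[F]_\alpha\le C[f]_\alpha$. We say that $X$ has $\LC{k}$ if, for $0\le m\le k$, every $L$-Lipschitz map $S^m\to X$ has a $CL$-Lipschitz extension to the unit ball. Property $\LC{0}$ is quasiconvexity.

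The properties $\LC{k}$ and $\HE{1}{k+1}$ are equivalent \cite{Almgren}, \cite[Theorem 1.5]{LS}. They hold for complete CAT(0) spaces, by coning, and for compact $k$-connected polyhedra \cite[Section 5]{LS}.

We often use the following elementary fact. If a map on a fixed connected finite polyhedron has $\alpha$-H\"older constant at most $H$ on each closed cell, then it has $\alpha$-H\"older constant at most $CH$, where $C$ depends on the polyhedron.

\subsection{On currents and isoperimetric inequalities}

We denote by $\I_m(X)$ the group of $m$-dimensional integral currents of Ambrosio and Kirchheim \cite{AK}. The mass measure of $T$ is $\|T\|$, its mass is $\M(T)$, and $[\sigma]$ is the current of an oriented polyhedral cell $\sigma$. The space $X$ has $\EI{k}$ if, for $1\le m\le k$, every cycle $Z\in\I_m(X)$ bounds some $S\in\I_{m+1}(X)$ with
\begin{equation}\label{eq:EI}
\M(S)\le C\,\M(Z)^{(m+1)/m}.
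\end{equation}
It has a \emph{quadratic Dehn function} if every Lipschitz loop of length $\ell$ bounds a Lipschitz disc of area at most $C\ell^2$. This clearly follows from $\LC{1}$. We rely on four known results.

\begin{enumerate}[(F1)]
\item \cite[Section 5]{AK} Let $T\in\I_m(X)$, $m\ge1$, and $B_t=B(x,t)$. For almost every $t$ we have $T\rest B_t\in\I_m(X)$ and
\[ \M\big(\partial(T\rest B_t)-(\partial T)\rest B_t\big)\le\tfrac{d}{dt}\|T\|(B_t). \]
\item \cite[Theorem 10.6]{AK}, \cite[Lemma 3.4]{Wenger} Under $\EI{k}$, the filling in \eqref{eq:EI} can be chosen so that $\|S\|(B(x,r))\ge r^{m+1}/C$ whenever $x\in\spt S$ and $r\le\dist(x,\spt Z)$. In particular, $\spt S$ lies within distance $C\M(Z)^{1/m}$ of $\spt Z$.
\item \cite[Corollary 1.2]{BWY} A complete space of finite Nagata dimension which has $\LC{k}$ has $\EI{k}$. Doubling spaces have finite Nagata dimension \cite{LS}.
\item \cite[Theorem 1.4]{LWY} A proper geodesic space with a quadratic Dehn function has $\HE{\alpha}{2}$ for every $\alpha<1$.
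\end{enumerate}

\subsection{H\"older means}

Let $\Delta^j$ be the simplex of weights $\mathbf w=(w_0,\dots,w_j)$ with $w_i\ge0$ and $\sum w_i=1$.

\begin{definition}\label{def:means}
A system of \emph{$\alpha$-H\"older means of order $m$} assigns to each $\mathbf p=(p_0,\dots,p_j)\in X^{j+1}$, $0\le j\le m$, a map $\mean(\mathbf p,\cdot)\colon\Delta^j\to X$ such that
\begin{enumerate}[(a)]
\item the mean of a single point is that point;
\item if $w_i=0$, then deleting $p_i$ and $w_i$ does not change $\mean(\mathbf p,\mathbf w)$;
\item $[\mean(\mathbf p,\cdot)]_\alpha\le C\diam\mathbf p$.
\end{enumerate}
\end{definition}

In a CAT(0) space the geodesic inductive mean used in \cite{DS}, with the points taken in a fixed order, is such a system with $\alpha=1$. In a general geodesic space it need not be continuous in the weights, and we have to construct a substitute. The next lemma is Whitney's classical argument.

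\begin{lemma}\label{lem:whitney}
The space $X$ has $\HE{\alpha}{m}$ if and only if it has $\alpha$-H\"older means of order $m$. In this case $X$ is $(m-1)$-connected.
\end{lemma}

\begin{proof}
Given $\HE{\alpha}{m}$, we define the means by induction on $j$, extending to $\Delta^j$ the map which (b) prescribes on $\partial\Delta^j$.

Conversely, let $f\colon A\to X$ be $\alpha$-H\"older. By completeness we may assume that $A\subset\R^m$ is closed. Take a Whitney triangulation of $\R^m\setminus A$: its simplices are uniformly nondegenerate, with diameters comparable to their distances from $A$. Order its vertices, let $a(x)$ be a point of $A$ nearest to $x$, and on a simplex with vertices $v_0<\dots<v_j$ put
\[ F\Big(\sum_i w_iv_i\Big)=\mean\big((f(a(v_0)),\dots,f(a(v_j))),\mathbf w\big). \]
This is well defined by (b). By (a)--(c), we have $[F]_\alpha\le C[f]_\alpha$ on each simplex, and
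\[ d\big(F(x),f(a(x))\big)\le C[f]_\alpha\dist(x,A)^\alpha . \]
If $|x-y|\le\frac12\dist(x,A)$, the segment $[x,y]$ meets boundedly many simplices and we use the first bound. Otherwise we use the second bound at $x$ and at $y$. In both cases $d(F(x),F(y))\le C[f]_\alpha|x-y|^\alpha$.

A mean of $\mathbf p$ lies within $C\diam\mathbf p$ of $p_0$. Hence the same formula extends every continuous map on a closed set continuously, and $X$ is $(m-1)$-connected.
\end{proof}

\section{From contractivity to H\"older limits}\label{sec:convergence}

Fix $0<\beta\le1$. Our data are $\beta$-H\"older maps $c\colon\partial R\to X$, where $R\subset\R^n$ is an axis-parallel cube. If $R$ has side $\ell$, we measure $c$ by
\[ \delta(c)=\ell^\beta[c]_\beta , \]
which does not change when $R$ is translated or rescaled.

\begin{definition}
A \emph{refinement rule} $\T$ of ratio $\lambda<1$ assigns to each $\beta$-H\"older map $c\colon\partial Q\to X$ finitely many disjoint closed cubes $R_i\subset[\frac14,\frac34]^n$ of side $\lambda$, and an extension $\T(c)$ of $c$ to the perforated cube $Q\setminus\bigcup_i\inte R_i$.
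\end{definition}

The following are the counterparts of the two conditions of \cite{DS}.

\begin{definition}
The rule $\T$ has \emph{contractivity factor} $\mu<1$ if $\delta(\T(c)|_{\partial R_i})\le\mu\,\delta(c)$ for all $c$ and $i$. It is \emph{displacement-safe} if $[\T(c)]_\beta\le L\,\delta(c)$, with $L$ independent of $c$.
\end{definition}

\begin{theorem}\label{thm:convergence}
Let $0<\alpha\le\beta$, and let $\T$ be a displacement-safe rule of ratio $\lambda$ with contractivity factor $\mu\le\lambda^\alpha$. Then every $\beta$-H\"older map $c\colon\partial Q\to X$ has an extension $F\colon Q\to X$ with $[F]_\alpha\le C\delta(c)$, where $C$ depends only on $n,\alpha,\lambda$ and $L$.
\end{theorem}

\begin{proof}
We apply $\T$ to $c$, then (after rescaling) to the data on each $\partial R_i$, and so on. A cube $R$ of level $j$ has side $\lambda^j$, and its data have size at most $\lambda^{\alpha j}\delta(c)$. Let $R^*$ be its perforated part. The process defines $F$ on the union $\Omega$ of all the sets $R^*$, which is dense in $Q$. For $x,y\in R^*$ we have $|x-y|\le\sqrt n\,\lambda^j$, and therefore
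\begin{equation}\label{eq:piece}
d(F(x),F(y))\le L\lambda^{\alpha j}\delta(c)\big(\lambda^{-j}|x-y|\big)^\beta\le C\delta(c)|x-y|^\alpha .
\end{equation}
The perforated part of a cube meets that of its parent. Summing \eqref{eq:piece} over the levels $j,j+1,\dots$ we get
\begin{equation}\label{eq:osc}
\diam F(R\cap\Omega)\le C\delta(c)\lambda^{\alpha j}.
\end{equation}
It follows that
\begin{equation}\label{eq:boundary}
d(F(x),F(x'))\le C\delta(c)|x-x'|^\alpha,\qquad x\in R\cap\Omega,\quad x'\in\partial R .
\end{equation}
Indeed, either $x\in R^*$ and \eqref{eq:piece} applies, or $|x-x'|\ge\lambda^j/4$ and \eqref{eq:osc} applies.

Now let $x\ne y$ be in $\Omega$, and let $R$ be the smallest cube of the process containing both. Put $x'=x$ if $x\in R^*$. Otherwise let $x'$ be the point where $[x,y]$ leaves the child of $R$ that contains $x$. Define $y'$ in the same way. Then $x',y'\in R^*\cap[x,y]$, so \eqref{eq:piece} and \eqref{eq:boundary} give $d(F(x),F(y))\le C\delta(c)|x-y|^\alpha$. Since $X$ is complete, $F$ extends to $Q$.
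\end{proof}

\begin{remark}
The constant $L$ has no effect on the exponent. Thus only the number and the size of the holes have to be estimated, while $L$ may come from a finiteness argument.
\end{remark}

\section{Refinement based on isoperimetric fillings}\label{sec:rule}

\subsection{A discrete isoperimetric inequality}

Let $\mathcal C_j$ be the free abelian group on the tuples $(x_0,\dots,x_j)\in X^{j+1}$, repetitions allowed, with the usual alternating boundary operator. For $z\in\mathcal C_j$ let $|z|$ be the sum of the absolute values of its coefficients. The \emph{mesh} of $z$ is the largest diameter of a tuple appearing in $z$, and the \emph{vertices} of $z$ are the entries of these tuples.

\begin{proposition}\label{prop:discrete}
Let $X$ be quasiconvex and have $\EI{k}$. Let $z\in\mathcal C_k$ be a cycle of mesh at most $r$ with $|z|\le v$, where $v\ge2$. Then $z=\partial b$ for a chain $b\in\mathcal C_{k+1}$ of mesh at most $Cr$, such that
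\[ |b|\le C\,v^{(k+1)/k}(\log v)^{k+1}. \]
Every vertex of $b$ is within distance $Cvr$ of a vertex of $z$.
\end{proposition}

The proof is given in the appendix. In finite Nagata dimension, chains of this kind come from the deformation theorem of \cite{BWY}. We avoid any assumption on the dimension at the cost of the logarithm, which is harmless here.

\subsection{The refinement rule}

\begin{proposition}\label{prop:rule}
Let $k\ge2$ and $0<\alpha<\beta\le1$. Assume that $X$ is quasiconvex and has $\EI{k}$ and $\HE{\beta}{k}$. Then there is a displacement-safe rule in dimension $n=k+1$ whose ratio and contractivity factor satisfy $\mu\le\lambda^\alpha$.
\end{proposition}

\begin{proof}
Fix $\beta$-H\"older means of order $k$, and a large integer $N$. The constants $C$ below do not depend on $N$, while the constants $C_N$ may. Given $c\colon\partial Q\to X$, put $\varepsilon=N^{-\beta}\delta(c)$. We may assume $\delta(c)>0$.

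\emph{Step 1: sampling.} Let $\Sigma$ be the standard triangulation of the grid of side $1/N$ on $\partial Q$, with its vertices ordered. Applying $c$ to the vertices of the fundamental cycle of $\Sigma$, we get a cycle $z\in\mathcal C_k$ of mesh at most $C\varepsilon$ with $|z|\le CN^k$. By Proposition~\ref{prop:discrete}, $z=\partial b$, where $b$ has mesh at most $C\varepsilon$ and $|b|\le C(N\log N)^n$. Let $P$ consist of the vertices of $b$ and the images of the vertices of $\Sigma$. Then $\#P\le C_N$ and $\diam P\le C_N\delta(c)$.

\emph{Step 2: a finite complex.} Let $K_0$ be the complex with one $j$-simplex for each tuple in $P^{j+1}$, $j\le k$, in which faces are obtained by deleting entries. It is the $k$-skeleton of the contractible complex of all tuples in $P$, so it is $(k-1)$-connected. The values of $c$ at the vertices define a map $\partial Q\to K_0$ which is affine on each ordered simplex of $\Sigma$.

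Give the mapping cylinder of this map the cells $s\times\{0\}$ and $s\times[0,1]$, $s\in\Sigma$, together with the cells of $K_0$. Let $K$ be its $k$-skeleton. Then $K$ is a finite $(k-1)$-connected polyhedron containing $\partial Q\times\{0\}$.

Define $\varphi\colon K\to X$ by the means on $K_0$ and by $c$ on $\partial Q\times\{0\}$. When a simplex $s\in\Sigma$ is identified with a standard simplex, $\varphi$ has $\beta$-H\"older constant at most $C\varepsilon$ at both ends of $s\times[0,1]$. If $s$ is a vertex, the two values agree and we let $\varphi$ be constant on $s\times[0,1]$. Using $\HE{\beta}{k}$, we extend $\varphi$ over the prisms $s\times[0,1]$ for $\dim s=1,\dots,k-1$ in turn, again with constant $C\varepsilon$. On every cell of $K$, the map $\varphi$ has $\beta$-H\"older constant at most $C_N\delta(c)$.

\emph{Step 3: the holes.} Let $g_0\colon\partial Q\to K$ be the inclusion of $\partial Q\times\{0\}$. As a cellular cycle, $g_0$ is a signed sum of the boundaries of the prisms $s\times[0,1]$ with $\dim s=k$, and of the boundaries of the tuples of $b$, repeated according to multiplicity. We parametrize each of these boundaries by $\partial Q$, using a fixed bi-Lipschitz homeomorphism of the appropriate orientation onto $\partial(\Delta^k\times[0,1])$ or $\partial\Delta^n$. This gives Lipschitz maps $g_1,\dots,g_M\colon\partial Q\to K$ with
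\begin{equation}\label{eq:holes}
[g_0]=\sum_{i=1}^M[g_i]\ \text{ in }H_k(K),\qquad M\le C(N\log N)^n,\qquad\delta(\varphi\circ g_i)\le C\varepsilon\quad(i\ge1).
\end{equation}
Choose $M$ disjoint cubes $R_i\subset[\frac14,\frac34]^n$ of side $\lambda=(CN\log N)^{-1}$, in positions depending only on $N$ and $M$.

Prescribe $g_0$ on $\partial Q$ and a rescaled copy of $g_i$ on $\partial R_i$. Since $K$ is $(k-1)$-connected and $k\ge2$, the only obstruction to extending this map over the perforated cube is $[g_0]-\sum_{i\ge1}[g_i]\in\pi_k(K)$. It vanishes by \eqref{eq:holes} and the Hurewicz theorem. A finite polyhedron is a Lipschitz neighbourhood retract in a Euclidean space, so the extension $g$ can be taken Lipschitz. We set $\T(c)=\varphi\circ g$.

\emph{Step 4: the two conditions.} For fixed $N$ there are only finitely many combinatorial possibilities for $(K,g_0,\dots,g_M)$. We fix one metric on $K$ and one map $g$ for each. Then $[\T(c)]_\beta\le C_N\delta(c)$, so $\T$ is displacement-safe. By \eqref{eq:holes} we may take $\mu=CN^{-\beta}$. Since $\alpha<\beta$, we have $\mu\le(CN\log N)^{-\alpha}=\lambda^\alpha$ once $N$ is large.
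\end{proof}

\subsection{H\"older extensions and asymptotic cones}

\begin{theorem}\label{thm:holder}
Let $k\ge2$ and let $X$ be a complete quasiconvex metric space with $\EI{k}$. If $X$ has $\HE{\alpha}{2}$ for every $\alpha<1$, then it has $\HE{\alpha}{k+1}$ for every $\alpha<1$.
\end{theorem}

\begin{proof}
By induction on $k$ we may assume $\HE{\beta}{k}$ for every $\beta<1$. Given $\alpha<1$, choose $\beta\in(\alpha,1)$ and $\beta$-H\"older means of order $k$. For $\mathbf p\in X^{k+2}$, these means define a map on $\partial\Delta^{k+1}$ with $\beta$-H\"older constant at most $C\diam\mathbf p$. The simplex $\Delta^{k+1}$ is bi-Lipschitz equivalent to $Q$. Hence, by Proposition~\ref{prop:rule} and Theorem~\ref{thm:convergence}, this map has an extension $\mean(\mathbf p,\cdot)$ with $\alpha$-H\"older constant at most $C\diam\mathbf p$. We obtain $\alpha$-H\"older means of order $k+1$, and Lemma~\ref{lem:whitney} completes the proof.
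\end{proof}

This extends the theorems of \cite{Papasoglu} and \cite{LWY} to all dimensions.

\begin{corollary}\label{cor:cones}
Let $k\ge2$ and let $X$ be a proper geodesic space with a quadratic Dehn function and $\EI{k}$. Then $X$ and all its asymptotic cones have $\HE{\alpha}{k+1}$ for every $\alpha<1$, and are $k$-connected. The same holds for the asymptotic cones of any group acting properly and cocompactly by isometries on $X$.
\end{corollary}

\begin{proof}
For $X$ we combine (F4), Theorem~\ref{thm:holder} and Lemma~\ref{lem:whitney}. In an asymptotic cone, choose a representing sequence for each point, and define the means term by term. Conditions (a)--(c) are invariant under scaling and pass to the ultralimit. The cone is complete, so Lemma~\ref{lem:whitney} applies to it. Finally, the cones of the group are bi-Lipschitz equivalent to cones of $X$.
\end{proof}

\section{Examples without Lipschitz connectivity}\label{sec:examples}

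We now show that Corollary~\ref{cor:cones} fails for $\alpha=1$. Replacing cells by cells attached with a higher degree goes back to the surfaces of Pontryagin \cite{Pontryagin}. That a multiple of a cycle can be disproportionately cheap to fill is also well known, see \cite{Young}. We combine two coprime degrees, placed on separate sheets.

Fix $k\ge2$, so that $n\ge3$. For $q\in\{2,3\}$, let $M_q\supset\partial Q$ be the simplicial mapping cone of a simplicial map of degree $q$ from an $(n-1)$-sphere to $\partial Q$. Then $Q\cup M_q$ is homotopy equivalent to $S^n$, and
\begin{equation}\label{eq:moore}
\text{the image of }\ \partial\colon H_n(M_q,\partial Q)\to H_{n-1}(\partial Q)=\Z\ \text{ is }q\Z .
\end{equation}
For a suitable $e$ we embed $M_q$ piecewise linearly in $Q\times[0,1]^e$, so that it meets $Q=Q\times\{0\}$ exactly in $\partial Q$. To do this, triangulate $M_q$ with $\partial Q$ as a full subcomplex, and give each of the other vertices its own new coordinate.

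\begin{example}\label{ex:main}
Fix $J\ge1$ and integers $N_0,\dots,N_{J-1}\ge2$, to be chosen later. Put $\ell_0=1$ and $\ell_{j+1}=\ell_j/N_j$. A \emph{site} of level $j$ is an $n$-cube of side $\ell_j$, with a \emph{type} in $\{2,3\}$. The only site of level $0$ is $Q$, of type $2$. To each site $\sigma$ of level $j<J$ we glue three \emph{blocks} of level $j$, along their base $\sigma\times\{0\}$.
\begin{enumerate}[(i)]
\item The first block is $\sigma\times[0,\ell_j]^e$. It contains a scaled copy $M(\sigma)$ of $M_q$, where $q$ is the type of $\sigma$. Its \emph{shell} is $\sigma\cup M(\sigma)$.
\item The other two blocks are copies of $\sigma\times[0,\ell_j]$. Their shells are their boundaries, which we write as $\sigma\cup D_2(\sigma)$ and $\sigma\cup D_3(\sigma)$. Here $D_q(\sigma)$ is the union of the $2n+1$ faces other than the base, a disc with boundary $\partial\sigma$.
\end{enumerate}
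For $q=2,3$ we tile $D_q(\sigma)$ by cubes of side $\ell_{j+1}$. The tiles disjoint from $\sigma$ are sites of level $j+1$ and type $q$, termed the \emph{children} of $\sigma$. Sites of level $J$ are \emph{terminal} and receive no blocks.

Let $Y_J$ be the union of all blocks, with its length metric, and let $\widehat X_J$ be the union of all shells. Let $X_J$ be obtained from $\widehat X_J$ by removing the relative interiors of the non-terminal sites.

Finally, attach each $Y_J$, by a corner of $Q$, to the point $J$ of the ray $[0,\infty)$, and call the result $Y$. The unions of the ray with the sets $X_J$ and with the sets $\widehat X_J$ are closed subsets $X\subset\widehat X\subset Y$. We give them the induced metric.
\end{example}

The space $Y$ is obtained by gluing along convex sets. It is therefore a proper CAT(0) space in which the blocks are convex \cite[Chapter II.11]{BH}. Within $Y_J$, let $Y^j$ be the union of the blocks of level at most $j$, and put $Y^{-1}=Q$. Projecting the blocks of levels $J-1,\dots,j$ successively onto their bases gives a $1$-Lipschitz retraction $\rho_j\colon Y_J\to Y^{j-1}$. In particular, $\rho_J$ is the identity.

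\begin{proposition}\label{prop:good}
For every choice of the integers $N_j$, the space $X$ is doubling and has $\LC{k-1}$ and $\EI{k}$.
\end{proposition}

\begin{proof}
\emph{Doubling.} The children of a site are disjoint from it, so each point of $Y_J$ lies in boundedly many blocks. Thus $Y^j$, subdivided into cubes of side $\ell_j$, is a cube complex of bounded dimension and bounded valence. Also, every point of $Y_J$ is within $C_0\ell_{j+1}$ of $Y^j$, for a constant $C_0$.

Consider a ball of radius $r\le\diam Y_J\le C$ in $Y_J$. Let $j\le J-1$ be the least nonnegative index with $C_0\ell_{j+1}\le r/4$, or $j=J-1$ if there is none. Then $r\le C\ell_j$, and every point of $Y_J$ is within $r/4$ of $Y^j$. The concentric ball of radius $2r$ meets boundedly many cubes of $Y^j$, so its intersection with $Y^j$ is covered by boundedly many balls of radius $r/4$. Hence the spaces $Y_J$ are uniformly doubling. Their diameters are bounded, so $Y$ and its subsets are doubling.

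\emph{Lipschitz connectivity.} We use the following replacement. Let $F$ be an $L$-Lipschitz map from a closed ball of $\R^m$ to a metric space, and let $O_i$ be disjoint open sets missed by the boundary values of $F$. Assume that $\partial O_i\subset S_i$, where the sets $S_i$ avoid all the $O_l$ and have $\HE{1}{m}$ with a common constant. On $U_i=F^{-1}(O_i)$, replace $F$ by a $CL$-Lipschitz extension of $F|_{\partial U_i}$ with values in $S_i$. The new map avoids all the $O_i$ and has the same boundary values. It is $CL$-Lipschitz, as one sees by splitting a segment $[x,y]$ at the first exit from the set $U_i$ containing $x$ and at the last entry into the set $U_l$ containing $y$.

A Lipschitz sphere of dimension at most $k$ in $\widehat X$ can be coned off in $Y$. We apply the replacement to the sets (block)$\,\setminus\,$(shell), which are disjoint and open in $Y$. The shells are $k$-connected polyhedra of three similarity types, so we find that $\widehat X$ has $\LC{k}$.

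Next we apply the replacement in $\widehat X$ to the interiors of the non-terminal sites, which are disjoint and open in $\widehat X$. Their boundaries are $(k-1)$-connected and mutually similar, so $X$ has $\LC{k-1}$.

\emph{Isoperimetric inequalities.} By (F3), $X$ has $\EI{k-1}$ and $\widehat X$ has $\EI{k}$. It remains to fill $k$-cycles in $X$.

Each site $\tau$ of level $j+1$ and type $q$ has a current $E_\tau\in\I_n(X)$ with $\partial E_\tau=q\,\partial[\tau]$ and $\M(E_\tau)\le C\ell_{j+1}^n$. If $\tau$ is terminal we take $q[\tau]$. Otherwise we take a simplicial chain in $M(\tau)$, given by \eqref{eq:moore}. For a non-terminal site $\sigma$ of level $j$, with compatible orientations, put
\[ T_q=q[D_q(\sigma)]+\sum_{\tau\subset D_q(\sigma)}\big(E_\tau-q[\tau]\big),\qquad q=2,3, \]
where the sum is over the children of $\sigma$ of type $q$. Then $T_q$ is supported in $X$ and $\partial T_q=q\,\partial[\sigma]$. Therefore $G_\sigma=T_3-T_2$ satisfies
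\begin{equation}\label{eq:G}
G_\sigma\in\I_n(X),\qquad\partial G_\sigma=\partial[\sigma],\qquad\M(G_\sigma)\le C\ell_j^n ,
\end{equation}
with $C$ independent of $J$, $j$ and $N_j$.

Let $Z\in\I_k(X)$ be a cycle, and let $S\in\I_n(\widehat X)$ be a filling of $Z$ satisfying \eqref{eq:EI}. The interior of a non-terminal site $\sigma$ is an open Euclidean $n$-cube, is open in $\widehat X$, and is disjoint from $\spt Z$. By the constancy theorem, $S\rest\inte\sigma=\theta_\sigma[\sigma]$ for an integer $\theta_\sigma$. By \eqref{eq:G}, the series
\[ S'=S+\sum_\sigma\theta_\sigma\big(G_\sigma-[\sigma]\big) \]
converges in mass. Its sum is an integral current supported in $X$, with $\partial S'=Z$ and $\M(S')\le C\M(S)$.
\end{proof}

The integers $N_j$ are chosen by means of the next lemma.

\begin{lemma}\label{lem:sheets}
Let $K$ be a compact metric space, let $\Omega\subset K$ be an open set isometric to an open $n$-cube, and let $L>0$. For all sufficiently large $N$ the following holds. If $h\colon Q\to K$ is $L$-Lipschitz and $h(Q)\supset\Omega$, then at least half of the $N^n$ closed cubes $\tau$ of the regular subdivision of $\overline\Omega$ lie in $\Omega$ and admit a closed ball $B\subset\inte Q$ with
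\begin{equation}\label{eq:sheet}
h(B)\subset\Omega,\qquad h(\partial B)\cap\tau=\emptyset,\qquad\deg(h,B,y)=\pm1\quad(y\in\tau).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $h_i$ with grid parameters tending to infinity. Passing to a subsequence, we may assume that $h_i\to h$ uniformly. Then $h$ is Lipschitz and $h(Q)\supset\Omega$. By Rademacher's theorem and the area formula, almost every $y\in\Omega$ is the image of a point $x\in\inte Q$ at which $h$ has an invertible derivative. For a small ball $B$ about $x$ we have $h(B)\subset\Omega$, $y\notin h(\partial B)$ and $\deg(h,B,y)=\pm1$.

These properties are stable under small uniform perturbations of $h$ and small changes of $y$. Hence, for large $i$, the grid cubes containing $y$ lie in $\Omega$ and satisfy \eqref{eq:sheet} for $h_i$. By Fatou's lemma the proportion of such cubes tends to $1$, a contradiction.
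\end{proof}

Fix $J$, and suppose that $N_0,\dots,N_{j-1}$ have been chosen. They determine the union $K_j$ of the shells of level at most $j$. The interiors of the faces of the discs $D_q(\sigma)$, with $\sigma$ of level $j$, are open in $K_j$. We choose $N_j$ so that Lemma~\ref{lem:sheets} holds for each of these finitely many faces, with $K=K_j$ and $L=J$.

\begin{proposition}\label{prop:bad}
If $2^J>J^n$, then the inclusion $\partial Q\to X_J$ has no $J$-Lipschitz extension $f\colon Q\to X_J$.
\end{proposition}

\begin{proof}
Assume that $f$ exists. For a site $\sigma$, let $X_\sigma$ be the part of $X_J$ lying in $\sigma$ or in a block glued to $\sigma$ or to one of its descendants. This set is closed, and $X_\sigma\setminus\partial\sigma$ is open in $X_J$. We call a site $\sigma$ of level $j$ \emph{active} if there is an open set $U\subset\inte Q$ such that
\[ f(\overline U)\subset X_\sigma,\qquad f(\partial U)\subset\partial\sigma, \]
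and $\rho_j\circ f\colon(\overline U,\partial U)\to(\sigma,\partial\sigma)$ has degree $\pm1$. The site $Q$ is active, with $U=\inte Q$. We claim that an active site $\sigma$ of level $j<J$ has at least $2N_j^n$ active children.

The map $h=\rho_{j+1}\circ f\colon Q\to K_j$ is $J$-Lipschitz. It sends $\overline U$ into $W=D_2(\sigma)\cup D_3(\sigma)\cup M(\sigma)$, and $\partial U$ into $\partial\sigma$. Collapsing the complement of $U$ in $S^n=\R^n\cup\{\infty\}$ gives a map $S^n\to W/\partial\sigma$, and hence a class in
\[ H_n(W,\partial\sigma)=H_n(D_2(\sigma),\partial\sigma)\oplus H_n(D_3(\sigma),\partial\sigma)\oplus H_n(M(\sigma),\partial\sigma). \]
Since $\rho_j\circ h=\rho_j\circ f$ and $\rho_j$ fixes $\partial\sigma$, the boundary of this class is $\pm1\in H_{n-1}(\partial\sigma)$. By \eqref{eq:moore}, the class does not lie in the third summand. Thus its component in $H_n(D_q(\sigma),\partial\sigma)$ is nonzero for some $q$, and $h$ covers $D_q(\sigma)\setminus\partial\sigma$.

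We apply Lemma~\ref{lem:sheets} to the $2n+1$ faces of $D_q(\sigma)$. This gives at least $(2n+1)N_j^n/2\ge2N_j^n$ tiles $\tau$ satisfying \eqref{eq:sheet}. They lie in open faces, so they are children of $\sigma$. For such a tile and its ball $B$, put
\[ V=\inte B\cap f^{-1}(X_\tau\setminus\partial\tau). \]
Since $\rho_{j+1}(X_\tau)\subset\tau$, the set $f(\partial B)$ misses $X_\tau$. Hence $f(\overline V)\subset X_\tau$ and $f(\partial V)\subset\partial\tau$. Moreover $B\cap h^{-1}(\inte\tau)\subset V$, so by excision $h$ has degree $\pm1$ on $V$. Therefore $\tau$ is active, which proves the claim.

It follows that there are at least $2^J\ell_J^{-n}$ active terminal sites. They have disjoint interiors, and each is contained in $f(Q)$. Thus $2^J\le\mathcal H^n(f(Q))\le J^n$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:example}
For every $k\ge2$ there is a locally finite polyhedron of dimension $k+1$, with a proper, doubling, geodesic metric, which has a quadratic Dehn function, $\EI{k}$ and $\LC{k-1}$, but is not Lipschitz $k$-connected.
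\end{theorem}

\begin{proof}
Take the space $X$ of Example~\ref{ex:main}, with the above choice of the $N_j$ for each $J$. Proposition~\ref{prop:good} gives the positive properties, since $\LC{k-1}$ includes $\LC{1}$. Each $X_J$ is a $1$-Lipschitz retract of $X$, and the inclusions $\partial Q\to X_J$ are $1$-Lipschitz. By Proposition~\ref{prop:bad}, $X$ does not have $\HE{1}{k+1}$, that is, $\LC{k}$. Finally, $X$ is quasiconvex, so passing to its length metric is a bi-Lipschitz change, which preserves all these properties.
\end{proof}

\begin{remark}
Two natural changes of the hypotheses do not restore $\LC{k}$.
\begin{enumerate}[(a)]
\item By \cite[Corollary 1.3]{BWY}, the space of Theorem~\ref{thm:example} also satisfies coning inequalities up to dimension $k$.
\item Its Lipschitz $k$-spheres of volume $v$ bound Lipschitz \emph{balls} of volume at most $Cv^{(k+1)/k}$. This follows by the Hurewicz argument of \cite{Gromov,White}. One pushes the sphere into the $k$-skeleton of a fine triangulation, sweeping out arbitrarily little volume. The isoperimetric filling then becomes a simplicial chain. The skeleton is $(k-1)$-connected, so Step 3 in the proof of Proposition~\ref{prop:rule} assembles the simplices of this chain into a ball with no additional volume.
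\end{enumerate}
\end{remark}

The space of Theorem~\ref{thm:example} carries $(k+1)$-cycles which do not bound, and it is far from homogeneous. We do not know whether there is a counterexample of finite Nagata dimension with Euclidean isoperimetric inequalities in all dimensions, or one with a cocompact group of isometries.

\appendix
\renewcommand{\thetheorem}{A.\arabic{theorem}}

\section{Proof of the discrete isoperimetric inequality}

We realize the cycle as a current, fill it, and cut the filling repeatedly until only points remain. The cutting is the region-growing method of \cite{LR,GVY}, and the bookkeeping is Weil's double complex \cite{Weil}.

\subsection{Cutting currents into small pieces}

\begin{lemma}\label{lem:cut}
Let $(u_s)$ be finitely many currents in $\I_j(X)$, $j\ge1$, supported in $\bigcup_{a=1}^\kappa B(x_a,R)$, and let $m=\sum_s\M(u_s)$. There are disjoint Borel sets $A_a\subset B(x_a,2R)$ covering these balls, such that all the currents $u_s\rest A_a$ are integral and
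\[ \sum_{s,a}\M\big(\partial(u_s\rest A_a)\big)\le\sum_s\M(\partial u_s)+\frac{4m\log(\kappa+1)}{R}. \]
\end{lemma}

\begin{proof}
We may assume $m>0$. Suppose that $A_1,\dots,A_{a-1}$ have been removed, and let $\nu$ be the sum of the mass measures of the remaining currents. The function $\psi(t)=\nu(B(x_a,t))+m/\kappa$ is nondecreasing, and
\[ \int_R^{2R}\frac{\psi'(t)}{\psi(t)}\,dt\le\log\frac{\psi(2R)}{\psi(R)}\le\log(\kappa+1). \]
Hence $\psi'(t)\le\psi(t)\log(\kappa+1)/R$ on a subset of $[R,2R]$ of positive measure. Choose $t$ in this subset such that (F1) holds for all the remaining currents, and put $A_a=B(x_a,t)\setminus(A_1\cup\dots\cup A_{a-1})$. Splitting off $A_a$ increases the total boundary mass by at most $2\psi'(t)$. The values $\psi(t)$ of the $\kappa$ steps add up to at most $2m$, and the bound follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:discrete}}

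The hypotheses are invariant under scaling, so let $r=1$. Put $V=v^{(k+1)/k}$.

We first define a chain map $\Lambda\colon\mathcal C_j\to\I_j(X)$, $j\le k$. A point goes to its Dirac current, and a pair $(x,y)$ goes to a curve from $x$ to $y$ of length at most $Cd(x,y)$. A longer tuple $s$ goes to a filling of $\Lambda(\partial s)$ as in (F2). By induction, $\Lambda(s)$ has mass at most $C(\diam s)^j$ and is supported within $C\diam s$ of $s$.

Let $S$ be a filling of $\Lambda(z)$ as in (F2), so that $\M(S)\le CV$. Among the points of $\spt S$ at distance more than $1$ from $\spt\Lambda(z)$, take a maximal family with mutual distances greater than $2$. By the density bound it has at most $CV$ members. Adding the vertices of $z$, we obtain distinct points $x_1,\dots,x_\kappa$, with $\kappa\le CV$, each within $Cv$ of a vertex of $z$. For a constant $R$, the balls $B(x_a,R)$ cover $\spt S$ and the supports of $\Lambda(s)$ for all faces $s$ of the tuples of $z$. All currents below are supported in the union of these balls.

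Let $\mathcal C_{-1}=\Z$ be generated by the empty tuple, which is the boundary of each point. An element of $\mathcal C_i\otimes\I_j(X)$ is a finite sum $u=\sum_ss\otimes u_s$ over distinct tuples, and we put $\M(u)=\sum_s\M(u_s)$. For $i\ge0$, we call $u$ \emph{local} if $\diam(s\cup\spt u_s)\le C$ whenever $u_s\ne0$. The operators $\partial'=\partial\otimes1$ and $\partial''=1\otimes\partial$ commute.

For $0\le i\le k$, let $z_i\in\mathcal C_i\otimes\I_{k-i}(X)$ be the image of $z$ under
\[ (p_0,\dots,p_k)\mapsto(p_0,\dots,p_i)\otimes\Lambda(p_i,\dots,p_k). \]
These elements are local, and $z_i$ and $\partial''z_i$ have mass at most $Cv$. Since the Alexander--Whitney diagonal is a chain map and $\partial z=0$, we have
\begin{equation}\label{eq:AW}
\partial'z_0=\Lambda(z),\qquad\partial'z_{i+1}+(-1)^i\partial''z_i=0\quad(0\le i<k).
\end{equation}

We now construct $u^i\in\mathcal C_i\otimes\I_{k-i}(X)$ for $-1\le i\le k$, and $b^i\in\mathcal C_i\otimes\I_{k+1-i}(X)$ for $0\le i\le k+1$. We start with $u^{-1}=S$. Given $u^{i-1}$ with $\partial'u^{i-1}=0$, apply Lemma~\ref{lem:cut} to its components and put
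\[ b^i=\sum_{a,s}(x_a,s)\otimes\big(u^{i-1}_s\rest A_a\big). \]
For $i=k+1$ the components are $0$-dimensional, and we use any partition into Borel sets $A_a\subset B(x_a,2R)$. For $i\le k$ we then put
\[ u^i=z_i-(-1)^i\partial''b^i . \]

Restriction to $A_a$ is additive, and $\partial(x_a,s)=s-(x_a,\partial s)$. Hence $\partial'u^{i-1}=0$ implies $\partial'b^i=u^{i-1}$. By \eqref{eq:AW}, $\partial'u^0=\Lambda(z)-\partial S=0$. For $1\le i\le k$ we have $\partial''u^{i-1}=\partial''z_{i-1}$, and therefore
\[ \partial'u^i=\partial'z_i-(-1)^i\partial''z_{i-1}=0 . \]
Thus the construction can be continued.

The element $b^0$ is local because $A_a\subset B(x_a,2R)$. If $u^{i-1}_s\rest A_a\ne0$, then $x_a$ is within $2R$ of $\spt u^{i-1}_s$. So, by induction, all the $b^i$ and $u^i$ with $i\ge0$ are local. Moreover $\M(b^i)\le\M(u^{i-1})$, and Lemma~\ref{lem:cut} gives
\[ \M(u^i)\le Cv+C\log(\kappa+1)\,\M(u^{i-1}),\qquad0\le i\le k . \]
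It follows that $\M(b^{k+1})\le\M(u^k)\le CV(\log v)^{k+1}$.

Finally, let $\epsilon\colon\I_0(X)\to\Z$ be the sum of the multiplicities, and put $b=(1\otimes\epsilon)b^{k+1}$. Since $\epsilon$ vanishes on boundaries,
\[ \partial b=(1\otimes\epsilon)u^k=(1\otimes\epsilon)z_k=z . \]
The chain $b$ has mesh at most $C$ by locality, it satisfies $|b|\le\M(b^{k+1})$, and its vertices are among the points $x_a$. \qed

\end{document}
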